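# Semistable reduction of overconvergent F-isocrystals by finite étale covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an overconvergent $F$-isocrystal on an affine variety, over any field of characteristic $p$, acquires unipotent local monodromy on a finite étale cover. For curves this is Crew's global conjecture in its original, étale form. In every dimension, we show that the alteration in Kedlaya's semistable reduction theorem can be made finite étale over any prescribed affine open set that has étale coordinates.

## 1. Introduction

Let $k$ be a field of characteristic $p>0$. Let $K$ be a complete discretely valued field of characteristic $0$, with ring of integers $\mathcal O$, uniformizer $\pi$ and residue field $k$. Fix an isometric endomorphism $\sigma$ of $K$ lifting the $q$-power map, where $q=p^a$. "$F$-isocrystal" means $F^a$-isocrystal.

A *cover* is a finite étale surjection. A *smooth pair* $(\bar Y,Y)$ is a smooth separated $k$-scheme $\bar Y$ of finite type, together with the complement $Y$ of a strict normal crossings divisor. If $\bar Y$ is projective, we call it a *good compactification* of $Y$. Log isocrystals are always convergent and locally free, with nilpotent residues.

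### Previous results

Crew [Cr, §10] conjectured that an overconvergent $F$-isocrystal on a smooth curve becomes unipotent at infinity on a finite étale cover.

* Kedlaya [K1] proved this with a *generically* étale finite morphism. He obtained an étale one for unit-root isocrystals and left the general case open.
* In all dimensions, Kedlaya [K4] obtained a logarithmic extension after an alteration, with no control of where the alteration is étale. The later proof [K5] and Liu's version over Laurent series fields [Li] also use alterations.
* For smooth varieties over a *finite* field, Abe and Esnault [AE] showed that a finite étale cover kills the ramification. They use $\ell$-adic companions, and hence the Langlands correspondence. Their argument does not provide a good compactification of the cover.
* Langer and Zhang [LZ] replace proper surjections by finite étale covers for isocrystals that become *trivial*.

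I know of no earlier proof of Crew's conjecture over a general field.

### New results

Call a smooth affine $k$-scheme of pure dimension $d$ *admissible* if $d\le 3$ or if it admits an étale morphism to $\mathbb A^d$.

**Theorem 1.1.** *Let $k$ be perfect, $X$ a $k$-variety, and $E$ an overconvergent $F$-isocrystal on $X$. Let $U\subseteq X$ be any admissible dense open subset. Then there are an alteration $f:Y\to X$ which is finite étale over $U$, and a good compactification $\bar Y$ of $Y$, such that $f^*E$ extends to a log $F$-isocrystal on $\bar Y$.*

*For imperfect $k$, the same holds after replacing $k$ by some $k^{1/q^m}$, and $K$ by its extension $\sigma^m:K\to K$.*

Taking $U=X$ gives the following. For proper curves there is nothing to prove.

**Corollary 1.2.** *Crew's conjecture holds: in the main theorem of [K1], "generically étale" can be replaced by "étale". The same statement holds for all smooth affine surfaces and threefolds, and for all affine varieties étale over some $\mathbb A^d$.*

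Every smooth variety is covered by admissible open sets. So over a perfect field, semistable reduction holds étale locally on every smooth variety.

Theorem 1.1 combines two independent results. Arcs are defined in §2.1.

**Theorem 1.3.** *Let $k$ be arbitrary, $X$ an affine $k$-scheme of finite type, and $E$ an overconvergent $F$-isocrystal on $X$. There is a cover $X'\to X$ such that $E$ is unipotent along every arc of $X'$. Consequently, for every smooth pair $(\bar Y,Y)$ and every morphism $Y\to X'$, the pullback of $E$ extends to a log $F$-isocrystal on $\bar Y$.*

**Theorem 1.4.** *Let $k$ be perfect, $U$ admissible, and $h:U\to P$ a morphism to a projective $k$-scheme. Then some cover of $U$ has a good compactification to which $h$ extends.*

Theorem 1.4 does not assume resolution of singularities in dimension $\ge4$. In those dimensions Theorem 1.1 goes beyond [AE] even over finite fields.

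I do not prove Theorem 1.3 for non-affine $X$, nor Theorem 1.4 for all smooth affine varieties of dimension $\geq 4$.

### Sources of ideas

Using $p$-th powers to build étale covers goes back to Abhyankar and Katz; see also [K7] and [Ac]. Compactness of spaces of valuations entered this subject in [K3]. The idea of choosing a fibration after the cover is given is Achinger's [Ac], and the induction in §4 follows de Jong [dJ]. I also recall an unpublished manuscript of Bhatt and Snowden, *Refined alterations*, on making alterations étale near prescribed points. I have not been able to consult it, and it is not used here.

## 2. Preliminaries

Fix a complete extension $\breve K$ of $K$, with uniformizer $\pi$ and residue field $\bar k$, to which $\sigma$ extends. To construct it, take the direct limit of $K$ along $\sigma$, complete, and then take the completed maximal unramified extension. For a perfect $\bar k$-algebra $R$, put
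$$\mathcal O_R=W(R)\otimes_{W(\bar k)}\mathcal O_{\breve K},\qquad K_R=\mathcal O_R[1/p].$$

### 2.1. Arcs

Let $\kappa\supseteq\bar k$ be algebraically closed and let $L=\kappa((t))$. Let $\mathcal R_L$ be the Robba ring over $K_\kappa$. Its integral subring $\mathcal R_L^{\rm int}$ is a henselian discrete valuation ring with residue field $L$.

An *arc* of a $k$-scheme $X$ is a point $\gamma\in X(L)$, for any such $\kappa$. Let $E$ be an overconvergent $F$-isocrystal of rank $n$ on $X$. Lift the coordinates of $\gamma$ to $\mathcal R_L^{\rm int}$. For $\rho$ close to $1$, this maps the annulus $\rho<|t|<1$ into a strict neighbourhood on which $E$ is defined. Pullback gives a $(\varphi,\nabla)$-module $M_\gamma$ over $\mathcal R_L$, independent of choices up to the Taylor isomorphisms.

We call $E$ *unipotent along $\gamma$* if $M_\gamma$ is a successive extension of trivial connections. Put
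$$\operatorname{Sol}(\gamma)=(M_\gamma\otimes\mathcal R_L[\log t])^{\nabla=0}.$$
This $K_\kappa$-vector space has dimension at most $n$, with equality exactly when $E$ is unipotent along $\gamma$ [K5, §1.1].

A finite $\kappa$-embedding $\iota:L\to L'$ lifts to the integral Robba rings. The lift extends to the rings with logarithms, with the convention $\log[b]=0$ for $b\in\kappa^\times$. It induces an injection
$$\iota_*:\operatorname{Sol}(\gamma)\to\operatorname{Sol}(\iota\gamma).$$
By Taylor's formula, the Taylor isomorphism between two lifts identifies the two pullbacks of a horizontal section. So $\iota_*$ is independent of the lift and is compatible with composition.

**Lemma 2.1.** *If $L'/L$ is finite and normal, and $G=\operatorname{Aut}(L'/L)$, then $\operatorname{Sol}(\gamma_{L'})^G=\operatorname{Sol}(\gamma)$.*

*Proof.* If $L'/L$ is Galois, then $\mathcal R_{L'}^{\rm int}/\mathcal R_L^{\rm int}$ is unramified with group $G$. Hence $\mathcal R_{L'}[\log t]^G=\mathcal R_L[\log t]$, and the claim follows.

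It remains to treat purely inseparable extensions. By injectivity we may take $L'=L^{1/q^m}$. Up to twisting coefficients by the automorphism $\sigma^m$ of $K_\kappa$, the module $M_{\gamma_{L'}}$ is $(\varphi^m)^*M_\gamma\cong M_\gamma$. So the two solution spaces have the same dimension. ∎

### 2.2. Results of Kedlaya

**(A)** On a smooth pair $(\bar Y,Y)$, restriction from log isocrystals to isocrystals on $Y$ overconvergent along the boundary is fully faithful [K2, Theorem 6.4.5]. In particular, Frobenius structures extend to logarithmic extensions.

**(B)** Let $(\bar Y,Y)$ be a smooth pair. If an overconvergent $F$-isocrystal on $Y$ is unipotent along every arc whose image is a generic point of $Y$, then it extends to a log $F$-isocrystal on $\bar Y$.

Indeed, by [K2, Theorem 6.4.5] it suffices to have unipotent monodromy along each boundary component $D$. By [K2, Proposition 3.4.3 and §4.4], this can be tested on an annulus over any complete field that isometrically contains a lift of a dense affine open part of $D$. We take the field $K_\kappa$ with $\kappa=\overline{k(D)}$.

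**(C)** Let $k$ be algebraically closed and $X$ separated of finite type. For every overconvergent $F$-isocrystal $E$ on $X$, there are a proper surjection $f:Y\to X$ and a good compactification of $Y$ on which $f^*E$ extends to a log $F$-isocrystal. This is [K4, Theorem 2.4.4], combined with [dJ, Theorem 4.1].

### 2.3. Fibres over perfect rings

In the rest of §2, $k$ is algebraically closed and $\mathcal F$ is a log $F$-isocrystal on a good compactification $\bar Y$ of $Y$.

A *thickening* is a flat $\pi$-adic formal $\mathcal O$-scheme $\operatorname{Spf}S$ with a fine log structure, together with a log morphism from its reduction modulo $\pi$ to $\bar Y$. The isocrystal $\mathcal F$ has a value on each thickening. The value is locally a finite projective $S[1/p]$-module, and is compatible with pullback.

No finiteness assumption on $S$ is needed for this. Locally, the morphism lifts to a log smooth lift of $\bar Y$, and we pull back the realization of $\mathcal F$. Two such lifts give a map to the exactified product that sends the ideal of the diagonal into $\pi S$. This map lands in the closed tube of radius $|\pi|$, where the Taylor isomorphism is defined. The triple product gives the cocycle condition.

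Let $R$ be a perfect $k$-algebra. A fine log structure $\alpha$ on $\operatorname{Spec}R$ lifts functorially to $\operatorname{Spf}\mathcal O_R$ by $m\mapsto[\alpha(m)]$, as in [HK]. For $y\in\bar Y(R)$, apply this to the log structure pulled back from $\bar Y$. Write $\mathcal F[y]$ for the value of $\mathcal F$ on the resulting *Teichmüller thickening*. Concretely, one sends local coordinates adapted to the boundary to the Teichmüller lifts of their values at $y$.

Any other fine log structure on $\operatorname{Spec}R$ over $\bar Y$ receives a map from the pulled-back one, so it gives the same value. We therefore have the following compatibilities.

* The module $\mathcal F[y]$ is functorial in $\mathcal F$ and commutes with base change along $k$-algebra maps $R\to R'$.
* For a morphism of pairs $h$, we have $(h^*\mathcal F)[z]=\mathcal F[h(z)]$.
* The same construction without log structures defines $E[x]$ for an isocrystal $E$ on $X$ and $x\in X(R)$. If $\mathcal F$ extends $f^*E$ and $y\in Y(R)$, then $\mathcal F[y]=E[f(y)]$.

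Let $V\supseteq k$ be a valuation ring with fraction field $\Omega$, and let $y\in Y(\Omega)$. We write $\bar y\in\bar Y(V)$ for the extension of $y$. Its reduction to the residue field of $V$ is written $y_0$ and called the *centre* of $y$.

**Lemma 2.2.** *For each arc $y\in Y(L)$ there is an isomorphism*
$$\operatorname{ct}_y:\operatorname{Sol}(y)\xrightarrow{\sim}\mathcal F[y_0].$$
*It is natural in $\mathcal F$ and in the pair. For every finite $\kappa$-embedding $\iota:L\to L'$, we have $\operatorname{ct}_{\iota y}\circ\iota_*=\operatorname{ct}_y$.*

*Proof.* The point $\bar y$ makes $\mathcal O_\kappa[[t]]$, with the log structure defined by $t$, into a thickening. Restrict the value of $\mathcal F$ to the open unit disc. We get a module $M^+$ with a Frobenius structure and a logarithmic connection with nilpotent residue, and $M^+\otimes\mathcal R_L=M_y$. The locus $t=0$ is a Teichmüller thickening, so $M^+/tM^+=\mathcal F[y_0]$.

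By Dwork's trick for nilpotent residues [K6, §17.2], $M^+$ has a basis in which $t\,d/dt$ acts by a constant nilpotent matrix $N$. The solutions are then $\exp(-N\log t)v$ with $v$ constant. Thus $\operatorname{Sol}(y)\subset M^+[\log t]$. Setting $t=0$ and $\log t=0$ defines the isomorphism $\operatorname{ct}_y$. It is natural in $\mathcal F$ and in the pair.

Write $L'=\kappa((u))$. We may lift $\iota$ by $t\mapsto[b]u^e(1+uh)$, with $b\in\kappa^\times$ and $h\in\mathcal O_\kappa[[u]]$. This is a morphism of thickenings, and at the origins it induces the canonical morphism of Teichmüller thickenings. It sends $\log t$ to $e\log u+\log(1+uh)$, whose constant term is zero. This proves the last assertion, and also independence of the choice of $t$. ∎

## 3. Proof of Theorem 1.3

The second assertion follows from the first by (B).

For the first assertion we may assume $k=\bar k$. Indeed, a cover $X''\to X_{\bar k}$ descends to a cover $X_1\to X_{k_1}$ with $k_1/k$ finite separable. If $X'\to X$ is a cover splitting $X_1\to X$, then $X'_{\bar k}\to X_{\bar k}$ factors through $X''$.

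We may also assume that $X=\operatorname{Spec}A$ is connected. Let $n$ be the rank of $E$.

### 3.1. A closed set that detects monodromy

Choose $f:Y\to X$, a good compactification $\bar Y$, and an extension $\mathcal F$ of $f^*E$ as in (C). Apply de Jong's theorem to the components of the closure of $Y\times_XY$ in $\bar Y\times\bar Y$. We obtain a proper surjection $Z\to Y\times_XY$ and a good compactification $\bar Z$ to which the projections extend:
$$p_1,p_2:\bar Z\to\bar Y.$$
Since $fp_1=fp_2$ on $Z$, statement (A) gives an isomorphism
$$\theta:p_1^*\mathcal F\xrightarrow{\sim}p_2^*\mathcal F$$
extending the identity of the pullback of $E$.

Let $D\subseteq\bar Z$ be the reduced closed subscheme where $p_1=p_2$. If $R$ is perfect and $z\in D(R)$, then $\theta[z]$ is an automorphism of $\mathcal F[p_1z]=\mathcal F[p_2z]$, so it has a trace in $K_R$.

Apply this to the perfections of a finite affine open covering of $D$. The traces glue to an element of
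$$W\big(\Gamma(D^{\rm perf},\mathcal O)\big)\otimes_{W(k)}K=K^{\pi_0(D)}.$$
The equality holds because $D$ is projective. So there is a locally constant function $\chi:D\to K$ such that $\operatorname{Tr}\theta[z]=\chi(z)$ for every point $z$ of $D$ with values in a perfect field. In particular,
$$B=\{z\in D:\chi(z)\ne n\}$$
is closed in $\bar Z$.

**Definition.** A *bad datum* $(\Omega,V,g,z)$ consists of:

* an algebraically closed field $\Omega\supseteq k$ and a valuation ring $V\supseteq k$ of $\Omega$, of any rank;
* a $k$-automorphism $g$ of $\Omega$ that satisfies $gV=V$ and acts trivially on the residue field of $V$;
* a point $z\in Z(\Omega)$ such that $p_1z=g(p_2z)$ and $z_0\in B$.

Its *base point* is $x=f(p_2z)\in X(\Omega)$. Note that $gx=f(p_1z)=x$.

**Lemma 3.1.** *If $E$ is not unipotent along an arc $\gamma\in X(L)$, then there is a bad datum with $\Omega=\bar L$, base point $\gamma$, and $g\in\operatorname{Aut}(\bar L/L)$.*

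*Proof.* Lift $\gamma$ to $y\in Y(L')$, with $L'/L$ finite and normal. By Lemma 2.2, $\operatorname{Sol}(\gamma_{L'})$ has dimension $n$. By Lemma 2.1, some $g\in\operatorname{Aut}(L'/L)$ acts nontrivially on it. A nontrivial operator of finite order in characteristic $0$ has trace different from $n$.

Extend $g$ to $\bar L$, and let $V$ be the valuation ring of $\bar L$. Choose $z\in Z(L'')$ above $(gy,y)$, with $L''/L'$ finite. Lemma 2.2 gives
$$\operatorname{ct}_y=\theta[z_0]\circ\operatorname{ct}_{gy},\qquad \operatorname{ct}_{gy}\circ g_*=\operatorname{ct}_y .$$
The points $gy$ and $y$ have the same centre, so $z_0\in D$. The two formulas give $\operatorname{ct}_y\circ g_*=\theta[z_0]\circ\operatorname{ct}_y$. Therefore $\chi(z_0)=\operatorname{Tr}g_*\neq n$. ∎

**Lemma 3.2.** *In a bad datum with base point $x$, no point of $Y(\Omega)$ above $x$ is fixed by $g$.*

*Proof.* Let $\kappa$ be the residue field of $V$. Each $y\in Y(\Omega)$ above $x$ gives a $K_V$-submodule
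$$\Lambda=\mathcal F[\bar y]\subseteq\mathcal F[y]=E[x].$$
This submodule does not depend on $y$. Indeed, any two choices $(y_1,y_2)$ lift to a point $w\in Z(\Omega)$. Then $\theta[\bar w]:\mathcal F[\bar y_1]\to\mathcal F[\bar y_2]$ is an isomorphism inducing the identity of $E[x]$.

The automorphism $g$ acts semilinearly on $E[x]$ and carries $\mathcal F[\bar y]$ onto $\mathcal F[g\bar y]$. So it preserves $\Lambda$, and it acts linearly on the $n$-dimensional space $\Psi=\Lambda\otimes_{K_V}K_\kappa$. Because $g$ is trivial on $\kappa$, the map $g:\mathcal F[\bar y]\to\mathcal F[g\bar y]$ reduces to the identity of $\mathcal F[y_0]$.

Take $y=p_2z$. The action of $g$ on $\Lambda$ is the composite
$$\mathcal F[\bar y]\xrightarrow{\ g\ }\mathcal F[g\bar y]\xrightarrow{\theta[\bar z]}\mathcal F[\bar y].$$
So $g$ acts on $\Psi$ as $\theta[z_0]$, whose trace is not $n$. If some lift $y'$ of $x$ were fixed by $g$, then computing with $y'$ would show that $g$ acts trivially on $\Psi$. This is a contradiction. ∎

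### 3.2. Étale polynomials

Call a polynomial $P\in A[T]$ *special* if it is monic and $dP/dT=1$. Then $\operatorname{Spec}A[T]/(P)$ is a cover of $X$. For a homomorphism $x:A\to\Omega$, write $P_x\in\Omega[T]$ for the image of $P$.

**Lemma 3.3.** *Let $\Omega$ be an algebraically closed field, $V\supseteq k$ a valuation ring of $\Omega$, and $x:A\to\Omega$ a $k$-homomorphism with $V[x(A)]=\Omega\ne V$. Let $g$ be an automorphism of $\Omega$ with $gV=V$. Suppose that $g$ fixes $x(A)$ pointwise and fixes every root of $P_x$ for every special $P$. Then $g$ fixes every element algebraic over $\operatorname{Frac}x(A)$.*

*Proof.* Write the valuation multiplicatively. Among the images of finitely many generators of $A$, let $c$ have the largest absolute value. Then $V[c]=\Omega$. So $|c|>1$, and the powers of $|c|$ are cofinal in the value group.

Let $\alpha$ be a root of a nonzero polynomial $H\in x(A)[T]$. Fix $N>\deg H$ and put
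$$P_m=T^{pN}+T+c^mH(T)^p\qquad(m\ge1).$$
Each $P_m$ is the image of a special polynomial, so $g$ fixes its roots.

Write $c^{-m}P_m(\alpha+T)=\sum_jh_{m,j}T^j$. As $m\to\infty$, these coefficients tend to those of $H(\alpha+T)^p$. Hence $h_{m,0}\to0$, while for some $j\ge1$ the value $|h_{m,j}|$ is eventually constant and nonzero.

Fix $i\geq 0$. If all roots $\beta$ of $P_m$ satisfy $|\beta-\alpha|>|c|^{-i}$, then factoring $P_m$ gives $|h_{m,j}|\le|c|^{ij}|h_{m,0}|$. This inequality fails for large $m$. So there is a $g$-fixed element $\beta$ with $\alpha-\beta\in c^{-i}V$.

Since $g$ preserves $c^{-i}V$, we get $g\alpha-\alpha\in c^{-i}V$. This holds for every $i$, so $g\alpha=\alpha$. ∎

**Proposition 3.4.** *There is a finite set $\Sigma$ of special polynomials with the following property. In every bad datum, with base point $x$, the automorphism $g$ moves a root of $P_x$ for some $P\in\Sigma$.*

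*Proof.* Suppose not. For each finite set $\Sigma$, choose a bad datum in which $g$ fixes all these roots. Take the ultraproduct of these data along an ultrafilter containing all the sets $\{\Sigma:\Sigma\supseteq\Sigma_0\}$.

The conditions defining a bad datum are first order, with parameters in $k$. In particular, because $B$ is closed, the condition $z_0\in B$ says that finitely many forms, evaluated at normalized projective coordinates of $z$, lie in the maximal ideal of $V$. By Łoś's theorem we obtain a bad datum $(\Omega,V,g,z)$ such that

$(*)$ $g$ fixes every root of $P_x$, for every special $P$.

Put $V'=V[x(A)]$. This is a $g$-stable valuation ring, and its maximal ideal $\mathfrak m'$ is contained in $V$. We have $x\in X(V')$. Since $Z\to X$ is proper, we also have $z\in Z(V')$.

Now replace $\Omega$ by the algebraically closed field $V'/\mathfrak m'$, replace $V$ by $V/\mathfrak m'$, and reduce $g$ and $z$. The residue field of $V$ and the centre $z_0$ are unchanged, so we still have a bad datum. Property $(*)$ persists, because the monic polynomials $P_x$ split over $V'$. We have arranged that $V[x(A)]=\Omega$.

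If $V=\Omega$, then $g$ is the identity, since it is trivial on the residue field. Otherwise Lemma 3.3 applies. In both cases $g$ fixes the algebraic closure $\Omega_0$ of $\operatorname{Frac}x(A)$ in $\Omega$. Since $f$ is surjective and of finite type, $x$ lifts to $Y(\Omega_0)$. This contradicts Lemma 3.2. ∎

To finish the proof of Theorem 1.3, let $X'\to X$ be a cover over which all $P\in\Sigma$ split into linear factors. Let $\gamma\in X(L)$ be the image of an arc of $X'$. For $P\in\Sigma$, all roots of $P_\gamma$ lie in $L$, so they are fixed by $\operatorname{Aut}(\bar L/L)$. By Lemma 3.1 and Proposition 3.4, $E$ is unipotent along $\gamma$. ∎

**Remark.** These covers absorb tame monodromy as well as wild. For example, the cover $T\mapsto T^{2p}+T$ of $\mathbb A^1$ has ramification index $2p$ at infinity. So, contrary to the last sentence of [K1, §6], covers of $\mathbb A^1$ need not be totally wildly ramified there.

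## 4. Proof of Theorem 1.4

We may assume that $k$ is algebraically closed. Indeed, a solution over $\bar k$ is defined over a finite extension of $k$, and that extension is separable. Note also that covers of admissible schemes are admissible.

### 4.1. Extending morphisms

**Lemma 4.1.** *Let $U$ be smooth and affine, and let $h:U\to\mathbb P^r$ be a morphism. There is a cover $U_1\to U$ with the following property. If a cover $U'$ of $U_1$ has a good compactification, then it has one to which $h$ extends.*

*Proof.* The morphism $h$ is given by sections $s_0,\dots,s_r$ generating a line bundle $\mathcal L$. Since $U$ is affine, there are sections $s_i'$ of $\mathcal L^{-1}$ with $\sum s_is_i'=1$. They define a second morphism $h':U\to\mathbb P^r$.

List the functions $s_is_j'$ as $a_1,\dots,a_m$. Put $N=p(m+1)$ and
$$P(T)=T^N+\sum_{i=1}^m a_iT^{pi}+T+1.$$
The constant $1$ is a sum of some of the $a_i$. Hence the coefficient vector of $P$, viewed as a map $U\to\mathbb P^N$, is the composite of $(h,h')$ with a closed embedding $\mathbb P^r\times\mathbb P^r\to\mathbb P^N$.

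The polynomial $P$ is monic with derivative $1$, so it splits on some cover $U_1$. Its roots $\alpha_1,\dots,\alpha_N$ are units, because $P(0)=1$.

On a good compactification of $U'$, the divisors of the $\alpha_j$ are supported on the boundary. Principalization of monomial ideals [Go] separates their zeros and poles by blowing up boundary strata. The compactification remains good, and each $\alpha_j$ now extends to a morphism to $\mathbb P^1$.

Multiplication of binary linear forms is a morphism $(\mathbb P^1)^N\to\mathbb P^N$. So the coefficient map extends. By density its image lies in $\mathbb P^r\times\mathbb P^r$, and therefore $h$ extends. ∎

### 4.2. A fibration without degenerate fibres

**Proposition 4.2.** *Let $U\to\mathbb A^{m+1}$ be a connected cover, with $m\ge1$. Then there is a smooth projective family $C\to\mathbb A^m$ of geometrically connected curves such that $U$ is the complement in $C$ of $r\ge3$ disjoint sections.*

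*Proof.* Let $x=(x_0,\dots,x_m)$ be the coordinates on $\mathbb A^{m+1}$.

*Step 1: a constant attached to the cover.* Since $U$ is affine and étale over $\mathbb A^{m+1}$, we can write
$$\Gamma(U,\mathcal O_U)=k[x,y_1,\dots,y_e]/(F_1,\dots,F_e),$$
with $J=(\partial F_i/\partial y_j)$ invertible on $U$. In new variables $\epsilon,\delta$, write
$$J^{-1}F(x+\epsilon,y+\delta)=\delta-G(\epsilon,\delta).$$
Here $G$ has coefficients in $\Gamma(U,\mathcal O_U)$. Each of its monomials is divisible by some $\epsilon_i$ or has degree at least $2$ in $\delta$.

The coefficients of $G$ are integral over $k[x]$. So there is an integer $c\ge0$ with the following property. Let $v$ be a real valuation, trivial on $k$, on an extension field of $k$. At any point of $U$ over that field where all $v(x_i)\ge-p$, every coefficient of $G$ has valuation at least $-c$.

*Step 2: the fibration.* Choose a power $Q\ge3$ of $p$ such that $M=p(Q-1)\ge2c+1$. Put
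$$s_i=x_i^Q-x_0^Mx_i+x_{i-1}\qquad(1\le i\le m).$$
Let $R=k[s_1,\dots,s_m]$ and $S=\operatorname{Spec}R$.

We have $ds_i=dx_{i-1}-x_0^M\,dx_i$. So $ds_1,\dots,ds_m,dx_m$ is a basis of the differentials, and $U\to S$ is smooth of relative dimension $1$. The equations are successively monic in $x_1,\dots,x_m$. So $(x_0,s):\mathbb A^{m+1}\to\mathbb A^1_S$ is finite free of rank $Q^m$.

*Step 3: the branches at infinity.* Put $\tau=1/x_0$, and let $v$ be the $\tau$-adic valuation on $R((\tau))$. Substituting $x_i=\tau^{-p}w_i$ for $i\geq1$ turns the equations into
$$w_i^Q-w_i=b_i,\qquad b_i=\tau^{pQ}(s_i-x_{i-1}).$$
Inductively $v(x_{i-1})\ge-p$, so $v(b_i)>0$. The solutions are
$$w_i=\lambda_i-\sum_{j\ge0}b_i^{Q^j},\qquad \lambda_i\in\mathbb F_Q.$$
Thus, over $R((\tau))$, the morphism $(x_0,s)$ splits into $Q^m$ disjoint sections $\xi\in\mathbb A^{m+1}(R((\tau)))$.

Let $\xi^0\in\mathbb A^{m+1}(k((\tau)))$ be the specialization of $\xi$ at $s=0$. Induction on $i$ gives $v(b_i-b_i^0)\ge pQ$ and $v(x_i-x_i^0)\ge pQ-p$. So, coordinate by coordinate,
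$$v(\xi^0)\ge-p,\qquad v(\xi-\xi^0)\ge M.$$

*Step 4: the cover is constant along each branch.* Let $L=k((u))$ be a finite Galois extension of $k((\tau))$ splitting $\xi^{0*}U$. Then $R((u))=R((\tau))\otimes_{k((\tau))}L$ is complete for the extension of $v$.

Let $\eta^0\in U(L)$ lie above $\xi^0$. Evaluate the coefficients of $G$ at $\eta^0$, and put $\epsilon=\xi-\xi^0$. Since $M\ge2c+1$, the map $\delta\mapsto G(\epsilon,\delta)$ preserves the ball $v(\delta)\ge c+1$ in $R((u))^e$. On that ball it increases the valuation of differences by at least $1$. Its unique fixed point defines a point $\eta\in U(R((u)))$ above $\xi$.

By uniqueness, the assignment $\eta^0\mapsto\eta$ is Galois equivariant, and $\eta$ specializes to $\eta^0$ at $s=0$. So the sections $\eta$ are distinct. They are therefore disjoint, since $\operatorname{Spec}R((u))$ is connected. Their number is the degree of the cover, so they split $\xi^*U$ over $R((u))$.

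Galois descent gives $\xi^*U\cong\xi^{0*}U\otimes_{k((\tau))}R((\tau))$. Taking all the branches $\xi$ together, we get
$$U\times_{\mathbb A^1_S}\operatorname{Spec}R((\tau))\cong\coprod_{j=1}^r\operatorname{Spec}R((u_j)).$$
Here each $k((u_j))$ is a finite separable extension of $k((\tau))$, and $r\ge Q^m\ge3$.

*Step 5: compactifying the fibres.* Let $C$ be the normalization of $\mathbb P^1_S$ in $U$. It is finite over $\mathbb P^1_S$, and equals $U$ over $\mathbb A^1_S$. The map $R[\tau]\to R[[\tau]]$ is regular, so normalization commutes with this base change. Hence the pullback of $C$ to $R[[\tau]]$ is $\coprod_j\operatorname{Spec}R[[u_j]]$.

It follows that $C\setminus U$ consists of $r$ disjoint sections, and that $C\to S$ is smooth along them. Thus $C\to S$ is smooth and projective. Its Stein factorization is a connected cover of $S$ with a section, so it equals $S$. The fibres are therefore geometrically connected. ∎

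### 4.3. The induction

We prove Theorem 1.4 by induction on $d=\dim U$. By Lemma 4.1, it is enough to show that every connected admissible $U$ of dimension $d$ has a cover with a good compactification.

For $d\le3$, $U$ itself has one, by resolution and embedded resolution in dimension at most three [CP].

Let $d\ge4$. An affine scheme of finite type with an étale map to $\mathbb A^d$ also has a *finite* étale map to $\mathbb A^d$ [Ac, §1.3 and §5]. So Proposition 4.2 presents $U$ as the complement of the sections in a smooth $r$-pointed curve $C\to S=\mathbb A^{d-1}$, of some genus $g$, with $r\ge3$.

Choose an odd prime $\ell\ne p$ and a cover $S_1\to S$ trivializing the $\ell$-torsion of the relative Jacobian. By [dJ, 2.24], there is a projective scheme ${}_\ell\overline M_{g,r}$ carrying a stable $r$-pointed curve, and a morphism $S_1\to{}_\ell\overline M_{g,r}$ along which this curve pulls back to $C_{S_1}$.

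By induction, this morphism extends to a good compactification $\bar S'$ of a connected cover $S'$ of $S_1$. Hence $C_{S'}$ extends to a stable pointed curve $\bar C\to\bar S'$. The cover $U'=U\times_SS'$ of $U$ is the complement in $\bar C$ of the sections and of the fibres over $\bar S'\setminus S'$.

This is the situation of [dJ, 4.23]. We have a projective semistable curve over a smooth projective base. It is smooth away from a strict normal crossings divisor, and it has disjoint sections in its smooth locus. By [dJ, 4.24–4.28 and 2.4], blowups centred outside $U'$ make $\bar C$ smooth and make the complement of $U'$ a strict normal crossings divisor. So $U'$ has a good compactification. ∎

## 5. Proof of Theorem 1.1

First let $k$ be perfect. Choose a compactification $\bar X$ of $X$ whose boundary is the support of a Cartier divisor. Choose a projective variety $P$ and a proper birational morphism $P\to\bar X$ that is an isomorphism over $U$. These exist by Nagata's theorem and the refined form of Chow's lemma [Co].

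Theorem 1.3 gives a cover $U_1\to U$ along all of whose arcs $E$ is unipotent. Apply Theorem 1.4 to $U_1\to P$ and take a connected component. We obtain a connected cover $U'\to U$ factoring through $U_1$, a good compactification $\bar Y$ of $U'$, and a morphism $\bar f:\bar Y\to\bar X$.

Since $U'\to U$ is proper and $U'$ is dense in $\bar Y$, we have $\bar f^{-1}(U)=U'$. Put $Y=\bar f^{-1}(X)$. Then $f:Y\to X$ is an alteration which is finite étale over $U$.

The complement $\bar Y\setminus Y$ is a divisor contained in $\bar Y\setminus U'$, so it has strict normal crossings. Every arc whose image is the generic point of $Y$ is an arc of $U'$, so $f^*E$ is unipotent along it. By (B), $f^*E$ extends to a log $F$-isocrystal on $\bar Y$.

If $k$ is imperfect, perform this construction over its perfect closure. The schemes and morphisms descend, with their stated properties, to some $k^{1/q^m}$. Unipotence along arcs depends only on the base change to $\bar k$, and (B) holds over any field. So the logarithmic extension exists over $k^{1/q^m}$. ∎
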